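\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\SSS}{\mathcal{S}}

\begin{document}

\title{$\CAT(-1)$ models of optimal dimension\\ for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract}
We show that every infinite hyperbolic group $G$ is quasiisometric to a piecewise hyperbolic $\CAT(-1)$ simplicial complex of dimension $\dim\partial G+1$, with bounded degree and finitely many shapes. This is the smallest possible dimension. More generally, if $Z$ is a complete bounded metric space of Nagata dimension $n\ge1$, then every snowflake of $Z$ is biLipschitz equivalent to the boundary of a $\CAT(-1)$ complex of dimension at most $n+1$. No doubling condition is needed, and we also obtain that every geodesic hyperbolic space of finite asymptotic dimension is roughly similar to a finite-dimensional $\CAT(-1)$ complex. The complexes are built by branching real hyperbolic space along convex hypersurfaces of small slope.}

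\tableofcontents

\section{Introduction}

There are two standard notions of negative curvature for metric spaces. The $\CAT(-1)$ condition controls triangles of all sizes, whereas Gromov hyperbolicity only sees the large ones. The first implies the second. The problem of going back, that is, of replacing a hyperbolic space or group by a $\CAT(-1)$ space with the same large-scale geometry, originates with Gromov~\cite{Gromov}, see also Bonk--Foertsch~\cite{BF} and Foertsch--Schroeder~\cite{FS}.

For a group $G$ one would like $G$ to act on the new space, but this is too much to ask. The recent preprint~\cite{OpenAI} constructs a hyperbolic group with no geometric action on any proper $\CAT(0)$ space. Even when there is an action on a $\CAT(-1)$ complex, it may require a higher dimension than the topology of $G$ suggests, as shown by Brady--Crisp~\cite{BC}.

Without the action the situation is better. By Bonk--Schramm~\cite{BoSc}, every geodesic hyperbolic space with bounded growth at some scale is roughly similar to a convex subset of a real hyperbolic space. This leaves two problems. First, the dimension of that convex set comes from Assouad's embedding theorem and is bounded only in terms of metric data. Can one instead reach the dimension predicted by the topology of the boundary? Second, what happens for spaces without bounded growth, such as curve graphs?

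We solve the first problem for all hyperbolic groups, and the second one for all spaces of finite asymptotic dimension. By a \emph{$\CAT(-1)$ complex} we mean a connected simplicial complex, built from geodesic simplices of real hyperbolic space with only finitely many isometry types, whose length metric is $\CAT(-1)$.

\begin{thm}\label{thm-group}
Let $G$ be a hyperbolic group which is not virtually free, equipped with a word metric. Then $G$ is roughly similar, and in particular quasiisometric, to a $\CAT(-1)$ complex of bounded degree and of dimension $\dim\partial G+1$.
\end{thm}

The excluded groups are quasiisometric to trees. The dimension is optimal, since the boundary of a locally finite $d$-dimensional $\CAT(0)$ complex has dimension at most $d-1$, see Bestvina--Mess~\cite{BM}. For torsion-free $G$ it equals the cohomological dimension, again by~\cite{BM}. Theorem~\ref{thm-group} can thus be seen as a negatively curved Eilenberg--Ganea theorem up to quasiisometry. It shows that the dimension gap in~\cite{BC} disappears when the group action is dropped.

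The theorem comes from the following filling result. The boundary of a $\CAT(-1)$ space is always equipped with the metric $e^{-(\xi|\xi')}$ from Bourdon~\cite{Bourdon}.

\begin{thm}\label{thm-bdy}
Let $(Z,d_Z)$ be a nonempty complete bounded metric space with Nagata dimension at most $n$, where $n\ge1$, and let $0<\al<1$. Then there is a visual $\CAT(-1)$ complex $Y$ of dimension at most $n+1$ such that $\partial Y$ is biLipschitz equivalent to $(Z,d_Z^\al)$. If $Z$ is doubling, then $Y$ has bounded degree.
\end{thm}

Since $\al$ can be close to $1$, lowering the dimension costs nothing in terms of growth.

\begin{cor}\label{cor-conf}
Let $G$ be as in Theorem~\ref{thm-group} and let $s$ be larger than the Ahlfors regular conformal dimension of $\partial G$. Then $G$ is quasiisometric to a $\CAT(-1)$ complex of bounded degree and of dimension $\dim\partial G+1$, whose boundary is Ahlfors $s$-regular.
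\end{cor}

For general spaces we prove the following result, in which local compactness is not assumed.

\begin{thm}\label{thm-space}
Let $(X,d)$ be a geodesic hyperbolic space and let $n\ge1$.
\begin{itemize}
\item[\textup{(a)}] Assume that $X$ is visual and that $\partial X$ has a visual metric with parameter $\eps$ and with Nagata dimension at most $n$. Then for every $0<\kappa<\eps$, the space $(X,\kappa d)$ is roughly isometric to a $\CAT(-1)$ complex of dimension at most $n+1$. The complex has bounded degree if $\partial X$ is doubling.
\item[\textup{(b)}] If $\asdim X\le n$, then $X$ is roughly similar to a $\CAT(-1)$ complex of dimension at most $n+1$.
\end{itemize}
\end{thm}

Part (b) applies to curve graphs, which are hyperbolic by Masur--Minsky~\cite{MM} and have finite asymptotic dimension by Bell--Fujiwara~\cite{BeFu}. Some restriction on $X$ is necessary. Indeed, Eskenazis--Mendel--Naor~\cite{EMN} found a metric space which has no coarse embedding into a $\CAT(0)$ space, while every metric space coarsely embeds into a geodesic hyperbolic space. (The metric $\log(1+d)$ is hyperbolic, and one can then use~\cite{BoSc}.)

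Several related results are known for nonpositive curvature. Buyalo~\cite{Buyalo} and Buyalo--Dranishnikov--Schroeder~\cite{BDS} embed hyperbolic spaces and groups quasiisometrically into products of trees, and for a group $\dim\partial G+1$ trees suffice. Haglund--Wise~\cite{HW} showed that hyperbolic groups are quasiisometric to $\CAT(0)$ cube complexes, and Petyt~\cite[Theorem~4.8]{Petyt} extended this to hyperbolic spaces of finite asymptotic dimension. All these models have flat cells. Their natural $\CAT(-1)$ counterparts would be right-angled hyperbolic buildings, but compact right-angled hyperbolic polytopes exist only in dimensions at most four.

We avoid right angles altogether. Our spaces branch over \emph{shadows}, which are regions in the upper half-space lying below $1$-Lipschitz graphs and having convex complements. The key observation, Lemma~\ref{lem-proj}, is that the nearest point projection onto the complement of one shadow never moves a point into another shadow. Consequently, branching over one shadow preserves the convexity of the complements of all the others, however their boundaries cross. Reshetnyak's gluing theorem can therefore be applied indefinitely.

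Other parts of the proof adapt known ideas. We map $Z$ to $\R^n$ by a lacunary series, as in Assouad~\cite{Assouad} and Lang--Schlichenmaier~\cite{LS}. Recovering a space from the components of preimages under such a light map is an idea of Cheeger--Kleiner~\cite{CK}, who used real-valued maps, and the identification of sheets is modeled on Laakso~\cite{Laakso}. Obtaining a convex set by removing pieces near infinity goes back to Anderson~\cite{Anderson}.

The paper is organized as follows. Section~\ref{sect-prelim} contains the definitions. The light map is constructed in Section~\ref{sect-light} and the shadows in Section~\ref{sect-shadows}. In Section~\ref{sect-branch} we build a branched $\CAT(-1)$ space containing one ray for each point of $Z$, and in Section~\ref{sect-core} we cut out a convex subcomplex close to these rays. The results stated above are deduced in Section~\ref{sect-proofs}.

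\section{Hyperbolic spaces and Nagata dimension}\label{sect-prelim}

We refer to Bridson--Haefliger~\cite{BH} for $\CAT(-1)$ spaces and to Buyalo--Schroeder~\cite{BuSch} for hyperbolic spaces. We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$. Here, and in terms $O(1)$, the constants may depend on the spaces and on the fixed parameters, but not on the points or scales considered.

Let $X$ be a metric space with base point $o$. The \emph{Gromov product} is
\[
(x|x')=\tfrac12\bigl(d(o,x)+d(o,x')-d(x,x')\bigr),
\]
and $X$ is \emph{hyperbolic} if there is $\delta\ge0$ such that
\begin{equation}\label{eq-hyp}
(x|x'')\ge\min\{(x|x'),(x'|x'')\}-\delta\quad\text{for all }x,x',x''\in X.
\end{equation}
The product and this inequality extend to $X\cup\partial X$, with a larger $\delta$. A metric on $\partial X$ is \emph{visual with parameter} $\eps$ if it is comparable to $e^{-\eps(\xi|\xi')}$. The space $X$ is \emph{visual} if there is $C$ such that each $x\in X$ satisfies $(x|\xi)\ge d(o,x)-C$ for some $\xi\in\partial X$.

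A subset is \emph{coarsely dense} if all points lie within a bounded distance from it. A \emph{rough isometry} is a map with coarsely dense image which preserves distances up to a bounded additive error. Two spaces are \emph{roughly similar} if they become roughly isometric after multiplying one of the metrics by a positive constant.

\begin{lem}\label{lem-tree}
Let $X$ be hyperbolic, $x,x'\in X$, $\xi,\xi'\in X\cup\partial X$ and $t,t'\ge0$. Assume that $d(o,x)$ and $(x|\xi)$ equal $t+O(1)$, and that $d(o,x')$ and $(x'|\xi')$ equal $t'+O(1)$. Then
\[
d(x,x')=t+t'-2\min\{t,t',(\xi|\xi')\}+O(1).
\]
\end{lem}

\begin{proof}
Applying \eqref{eq-hyp} along $x,\xi,\xi',x'$ gives $(x|x')\ge\min\{t,t',(\xi|\xi')\}-O(1)$. On the other hand, $(x|x')\le\min\{t,t'\}+O(1)$, and so \eqref{eq-hyp} along $\xi,x,x',\xi'$ gives $(\xi|\xi')\ge(x|x')-O(1)$.
\end{proof}

\begin{deff}
An \emph{$(n,s,D)$-cover} of a metric space is a cover $\UU_0\cup\dots\cup\UU_n$ by sets of diameter at most $D$, such that distinct members of the same family $\UU_i$ are at distance at least $s$. The space has \emph{asymptotic dimension} at most $n$ if for every $s>0$ it has an $(n,s,D)$-cover for some $D$. It has \emph{Nagata dimension} at most $n$ if one can take $D=cs$, with $c$ independent of $s$.
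\end{deff}

The Nagata dimension is a quasisymmetric invariant, by~\cite{LS}. For bounded spaces it coincides with the capacity dimension used in~\cite{Buyalo} and~\cite{BL}.

We need two facts about $\CAT(-1)$ spaces. First, since geodesics are unique, the fixed point set of a $1$-Lipschitz self-map is closed and convex. Second, gluing any family of copies of a complete $\CAT(-1)$ space along a nonempty closed convex subset gives a complete $\CAT(-1)$ space. This is Reshetnyak's theorem, see \cite[Theorem~II.11.3]{BH}. (For the completeness, note that a Cauchy sequence either has a subsequence in a single copy or approaches the common subset.)

\section{A light map from $Z$ to $\R^n$}\label{sect-light}

\emph{In Sections~\ref{sect-light}--\ref{sect-core} we fix $n\ge1$, $0<\al<1$ and a nonempty metric space $Z$ with $\diam Z\le1$, which has an $(n,s,cs)$-cover for every $s>0$.}

\medskip

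We denote the Euclidean norm on $\R^n$ by $|\cdot|$ and the maximum norm by $\|\cdot\|$. An \emph{$s$-chain} is a finite sequence whose consecutive points are at distance at most $s$. Two points of a set $E\subset Z$ belong to the same \emph{$s$-component} of $E$ if they are joined by an $s$-chain in $E$.

\begin{lem}\label{lem-g}
For every $s>0$ there is a map $g:Z\to[-1,1]^n$ such that
\[
\|g(z)-g(z')\|\le 6d_Z(z,z')/s,
\]
and with the following property. If $z_0,\dots,z_k$ is an $s/3$-chain with $\|g(z_l)-g(z_0)\|<\frac12$ for all $l$, then $d_Z(z_0,z_k)\le(c+1)s$.
\end{lem}

\begin{proof}
Take an $(n,s,cs)$-cover and let
\[
f_i(z)=\max\Bigl\{0,\,1-\frac3s\dist\Bigl(z,\bigcup\UU_i\Bigr)\Bigr\},\quad i=0,\dots,n,
\]
with $f_i=0$ if $\UU_i$ is empty. Put $g=(f_1-f_0,\dots,f_n-f_0)$. The Lipschitz bound is clear. Since $\max_if_i\equiv1$, we have $f_0=1-\max_i(f_i-f_0)$. Hence
\[
|f_i(z)-f_i(z')|\le2\|g(z)-g(z')\|\quad\text{for all }i.
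\]
Given a chain as in the statement, choose $i$ with $f_i(z_0)=1$. Then $f_i(z_l)>0$ for all $l$, so each $z_l$ is at distance less than $s/3$ from a member of $\UU_i$. These members are $s$-separated, and thus it is the same member for all $l$.
\end{proof}

Fix a negative integer power $\la$ of $2$, and put $\rho=\la^{1/\al}$. Since $\al<1$, we can choose $\la$ so small that
\begin{equation}\label{eq-la}
\la\le\frac1{32}\quad\text{and}\quad\frac\rho\la\le\frac1{48(c+2)}.
\end{equation}
Let $g_j$ be given by Lemma~\ref{lem-g} with $s=\rho^j$, and define
\[
\pi=\sum_{j=0}^\infty\la^jg_j:Z\longrightarrow\R^n.
\]
Note that $\|\pi\|\le\frac{32}{31}$.

\begin{prop}\label{prop-light}
Let $j\ge0$.
\begin{itemize}
\item[\textup{(a)}] If $d_Z(z,z')\le\rho^j$, then $\|\pi(z)-\pi(z')\|\le3\la^j$.
\item[\textup{(b)}] If $Q\subset\R^n$ is an axis-parallel cube with side length $\la^{j+1}$, then every $\rho^{j+1}$-component of $\pi^{-1}(Q)$ has diameter at most $(c+1)\rho^j$.
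\end{itemize}
\end{prop}

\begin{proof}
If $d_Z(z,z')\le(c+2)\rho^j$, then by \eqref{eq-la},
\begin{align}
\|\pi(z)-\pi(z')-\la^j(g_j(z)-g_j(z'))\|
&\le6(c+2)\rho^j\sum_{i<j}\Bigl(\frac\la\rho\Bigr)^i+2\sum_{i>j}\la^i\nonumber\\
&\le12(c+2)\frac\rho\la\la^j+4\la^{j+1}\le\tfrac38\la^j.\label{eq-main-term}
\end{align}
This implies (a).

For (b), let $z_0,z_1,\dots$ be a $\rho^{j+1}$-chain in $\pi^{-1}(Q)$. Assume inductively that $d_Z(z_0,z_l)\le(c+1)\rho^j$ for $l<k$. Then \eqref{eq-main-term} applies to $z_0$ and $z_l$ for all $l\le k$, and gives
\[
\|g_j(z_l)-g_j(z_0)\|\le\la+\tfrac38<\tfrac12.
\]
As $\rho\le\frac13$, Lemma~\ref{lem-g} shows that $d_Z(z_0,z_k)\le(c+1)\rho^j$.
\end{proof}

\section{Shadows of cubes in hyperbolic space}\label{sect-shadows}

Let $\HH=\R^n\times(0,\infty)$, equipped with the hyperbolic metric $(|dx|^2+dh^2)/h^2$. A \emph{cube of level} $j\ge1$ is a set
\[
Q=\la^j\bigl(m+\theta+(0,1)^n\bigr),\quad\text{where }m\in\Z^n\text{ and }\theta\in\{\tfrac14,\tfrac34\}^n.
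\]
From now on, all cubes are of this form. We put $d_Q(x)=\dist(x,\R^n\setminus Q)$. Choosing $\theta$ one coordinate at a time, we see that for every $x\in\R^n$ and $j\ge1$,
\begin{equation}\label{eq-deep}
\text{there is a cube $Q$ of level $j$ with }d_Q(x)\ge\tfrac14\la^j.
\end{equation}

Let $M=200n$, and let $N_Q$ consist of those $q\in Q$ which belong to $2^{-l}\Z^n$ for some integer $l$ with $d_Q(q)\le M2^{-l}$. This set is locally finite in $Q$. For $q\in N_Q$ let $r_q=\frac1{10}d_Q(q)$.

\begin{deff}
The \emph{shadow} of $Q$ is the open set
\[
D_Q=\bigcup_{q\in N_Q}\{(x,h)\in\HH:|x-q|^2+h^2<r_q^2\}.
\]
Its complement $C_Q=\HH\setminus D_Q$ is closed and convex, being an intersection of hyperbolic half-spaces.
\end{deff}

\begin{lem}\label{lem-psi}
We have $D_Q=\{(x,h)\in\HH:h<\psi_Q(x)\}$, where $\psi_Q:\R^n\to[0,\infty)$ is $1$-Lipschitz and
\[
\tfrac1{11}d_Q\le\psi_Q\le\tfrac19d_Q.
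\]
If $(x,h)\in\HH\cap\partial D_Q$ lies on the hemisphere with center $q\in N_Q$ and radius $r_q$, then $h\le r_q\le\frac{11}9h$.
\end{lem}

\begin{proof}
The function $\psi_Q$ is the supremum of the functions $(r_q^2-|x-q|^2)_+^{1/2}$, $q\in N_Q$. If $|x-q|\le r_q$, then $d_Q(x)\ge d_Q(q)-r_q=9r_q$. This gives the upper bound.

Given $x\in Q$, choose $l$ with $2d_Q(x)\le M2^{-l}<4d_Q(x)$, and let $q$ be a point of $2^{-l}\Z^n$ nearest to $x$. Then $|x-q|\le d_Q(x)/100$, and so $q\in N_Q$ and $r_q\ge0.099\,d_Q(x)$. The lower bound follows.

Hence, if the supremum at $x\in Q$ is attained for $q$, then $\psi_Q(x)\le r_q\le\frac{11}9\psi_Q(x)$. This is the last claim. The corresponding function has slope
\[
\frac{|x-q|}{\psi_Q(x)}\le\Bigl(\Bigl(\frac{11}9\Bigr)^2-1\Bigr)^{1/2}<1
\]
at $x$. Locally in $Q$, the supremum is a maximum of finitely many smooth functions. As $\psi_Q$ is continuous and vanishes outside $Q$, it is $1$-Lipschitz.
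\end{proof}

In particular, $\psi_Q\le\la^j/18$ if $Q$ has level $j$. Thus every compact subset of $\HH$ meets only finitely many shadows.

For $u=(x,h)$ and $v=(x',h')$ in $\HH$, we write $u\preceq v$ if $|x-x'|\le h'-h$. Since $\psi_Q$ is $1$-Lipschitz,
\begin{equation}\label{eq-down}
u\preceq v\ \text{ and }\ v\in D_Q\quad\Longrightarrow\quad u\in D_Q.
\end{equation}

\begin{lem}\label{lem-proj}
Let $P_Q:\HH\to C_Q$ be the nearest point projection. Then $u\preceq P_Q(u)$ for all $u\in\HH$.
\end{lem}

\begin{proof}
Let $u\in D_Q$ and $v=P_Q(u)$. By \eqref{eq-down}, the set $C_Q$ contains the Euclidean cone $\{w:v\preceq w\}$, which points upwards and has half-angle $45^\circ$. The geodesic from $v$ to $u$ makes an angle of at least $90^\circ$ with every direction in this cone. Hyperbolic and Euclidean angles agree, so the geodesic starts within $45^\circ$ of the downward vertical direction. It is a vertical segment or a descending arc of a circle centered on $\R^n$, and it therefore stays within $45^\circ$ of that direction. Thus $u\preceq v$.
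\end{proof}

The next lemma is only needed for the simplicial structure.

\begin{lem}\label{lem-triang}
Let $E$ be a compact subset of a hyperbolic hyperplane $\Sigma$. Then $\HH$ has a geodesic triangulation of bounded degree, with finitely many isometry types of simplices, such that the following hold.
\begin{itemize}
\item[\textup{(a)}] Each open simplex has a vertex such that this vertex and all points of the open simplex belong to exactly the same shadows.
\item[\textup{(b)}] No closed simplex meeting $E$ has points on both sides of $\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the Voronoi tessellation of the separated net $\{2^{-l}(m,1):m\in\Z^n,\ l\in\Z\}$ in $\HH$. Its tiles are compact convex polyhedra of bounded diameter. For a tile $V$, let $\SSS(V)$ consist of those hemispheres from the definition of the shadows $D_Q$ which meet $V\cap\partial D_Q$. We add $\Sigma$ to $\SSS(V)$ for the finitely many tiles meeting $E$.

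Normalize $V$ by the isometry $u\mapsto2^lu-(m,0)$ taking its center to $(0,1)$. The net points within a given bounded distance then belong to a fixed finite set. By Lemma~\ref{lem-psi}, the hemispheres in $\SSS(V)\setminus\{\Sigma\}$ get radii $\simeq1$. Moreover, each $q\in N_Q$ belongs to a lattice $2^{-k}\Z^n$ with $d_Q(q)\le M2^{-k}<2d_Q(q)$. The corners of $Q$ belong to the same lattice, and so $10r_q\in2^{-k}\Z$. It follows that the normalized hemispheres also belong to a fixed finite set. Thus, up to isometry, there are only finitely many configurations consisting of a tile, its neighbors and their families $\SSS$.

For an open face $F$ of the tessellation, let $\SSS(F)$ be the union of $\SSS(V)$ over all tiles $V\supset F$. Cut $F$ into relatively open convex cells by the hyperplanes in $\SSS(F)$. Since $\SSS(F')\supset\SSS(F)$ when $F'$ is a face of $F$, the relative boundary of each cell is a union of cells.

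Each cell $e\subset F$ lies in $D_Q$ or in $C_Q$. Otherwise, some $u\in e\cap\partial D_Q$ would be a limit of points from $e\cap D_Q$. Near $u$, the shadow is a finite union of open half-balls whose hemispheres pass through $u$. These hemispheres belong to $\SSS(F)$ and hence contain $e$, which is a contradiction.

Finally, choose a point in each cell in an isometry invariant way, for example the barycenter of its vertices in the hyperboloid model. In order of increasing dimension, triangulate each cell as the cone from this point over its boundary. Every open simplex lies in the same cell as its last vertex, which gives (a). The other claims are clear from the construction.
\end{proof}

\section{Branching over the shadows}\label{sect-branch}

A cube $Q$ is \emph{occupied} if it meets $\pi(Z)$. If $Q$ is occupied and has level $j$, we let $A_Q$ be the set of $\rho^j$-components of $\pi^{-1}(Q)$, and denote the component containing $z$ by $[z]_Q$. For $u\in\HH$, let $I(u)$ be the finite set of occupied cubes $Q$ with $u\in D_Q$.

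\begin{deff}
Let
\[
W=\Bigl\{(u,a):u\in\HH\text{ and }a\in\prod_{Q\in I(u)}A_Q\Bigr\}
\quad\text{and}\quad p(u,a)=u.
\]
We call $a_Q$ the \emph{$Q$-label} of the point $(u,a)$. A choice of one label for every occupied cube determines a section $\HH\to W$ of $p$, whose image is called a \emph{sheet}. The distance between $y,y'\in W$ is
\[
d(y,y')=\inf\sum_{i=1}^kd_{\HH}(p(y_{i-1}),p(y_i)),
\]
with the infimum over all sequences $y=y_0,\dots,y_k=y'$ in which any two consecutive points lie in a common sheet. The base point $o$ is the unique point over $(0,1)$.
\end{deff}

The map $p$ is $1$-Lipschitz and is isometric on each sheet. The $Q$-label is locally constant on $p^{-1}(D_Q)$. Indeed, a sufficiently short sequence starting there stays over $D_Q$, and consecutive points then have the same $Q$-label.

\begin{prop}\label{prop-W}
The space $W$ is complete and $\CAT(-1)$, and $p^{-1}(C_Q)$ is convex for every cube $Q$.
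\end{prop}

\begin{proof}
Enumerate the occupied cubes as $Q_1,Q_2,\dots$\,, and define $W_k$ in the same way as $W$, but using only $Q_1,\dots,Q_k$. Thus $W_0=\HH$.

Let $P:\HH\to\HH$ be $1$-Lipschitz, with
\begin{equation}\label{eq-lift}
I(P(u))\subset I(u)\quad\text{for all }u\in\HH.
\end{equation}
Then $(u,a)\mapsto(P(u),a|_{I(P(u))})$ is a well-defined self-map of $W$, and similarly of each $W_k$. It maps every sheet into itself and is therefore $1$-Lipschitz. By Lemma~\ref{lem-proj} and \eqref{eq-down}, this applies to $P=P_Q$ for every cube $Q$. The fixed point set of the lifted map is $p^{-1}(C_Q)$. So this set is closed and convex in any of the spaces $W_k$ and $W$ which is known to be $\CAT(-1)$.

Now $W_k$ is obtained by gluing copies of $W_{k-1}$, one for each element of $A_{Q_k}$, along $p^{-1}(C_{Q_k})$. By induction and Reshetnyak's theorem, every $W_k$ is complete and $\CAT(-1)$.

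Given $R>0$, choose $k$ so that the shadows of $Q_i$, $i>k$, miss the ball $B_{\HH}(p(o),4R)$. Then $W$ and $W_k$ have the same points and sheets over this ball. The distances between points of $\overline B(o,R)$ can be computed using sequences lying over it. Hence the closed balls $\overline B(o,R)$ in $W$ and in $W_k$ are isometric. The latter is complete and convex in $W_k$, and as $R$ was arbitrary, the proposition follows.
\end{proof}

If $y=(u,a)\in W$ and $u\preceq v$, then $I(v)\subset I(u)$, and we put $y^v=(v,a|_{I(v)})$. The points $y$ and $y^v$ lie in a common sheet, so $d(y,y^v)=d_{\HH}(u,v)$.

For $z\in Z$ and $t\ge0$, let $y(z,t)$ be the point over $(\pi(z),e^{-t})$ whose labels are $[z]_Q$. This makes sense since $D_Q\subset Q\times(0,\infty)$. The curve $y(z,\cdot\,)$ is a geodesic ray in a sheet, and starts within a bounded distance from $o$. We denote its end point by $\xi_z\in\partial W$. We also write
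\[
\tau(z,z')=\al\log\frac1{d_Z(z,z')}\in[0,\infty]\quad\text{and}\quad t_j=j\log\frac1\la.
\]
Thus $d_Z(z,z')\le\rho^j$ if and only if $\tau(z,z')\ge t_j$.

\begin{prop}\label{prop-dist}
For $z\ne z'$ we have $(\xi_z|\xi_{z'})=\tau(z,z')+O(1)$. Moreover, for all $z,z'\in Z$ and $t,t'\ge0$,
\begin{equation}\label{eq-dist}
d(y(z,t),y(z',t'))=t+t'-2\min\{t,t',\tau(z,z')\}+O(1).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem-tree}, formula \eqref{eq-dist} holds with $(\xi_z|\xi_{z'})$ in place of $\tau(z,z')$. It is therefore enough to prove the first claim.

Choose $j\ge0$ with $\rho^{j+1}<d_Z(z,z')\le\rho^j$, and let $v=(\pi(z),4\sqrt n\la^j)$. By Proposition~\ref{prop-light}\,(a), we have $(\pi(z),\la^j)\preceq v$ and $(\pi(z'),\la^j)\preceq v$. Every $Q\in I(v)$ thus contains $\pi(z)$ and $\pi(z')$. It also has level less than $j$, and so $[z]_Q=[z']_Q$. Hence $y(z,t_j)^v=y(z',t_j)^v$, which shows that $d(y(z,t_j),y(z',t_j))=O(1)$. Consequently,
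\[
(\xi_z|\xi_{z'})\ge t_j-O(1)\ge\tau(z,z')-O(1).
\]

Conversely, let $t$ be finite with $0\le t\le(\xi_z|\xi_{z'})$, and put $h=e^{-t}$. Then $d(y(z,t),y(z',t))\le R$ for a constant $R$. The geodesic between these two points projects into
\[
B=\{(x',h')\in\HH:|x'-\pi(z)|\le e^Rh\text{ and }h'\le e^Rh\}.
\]
Let $k$ be the largest integer with $\la^k\ge100e^Rh$. If $k\ge1$, then \eqref{eq-deep} and Lemma~\ref{lem-psi} provide a cube $Q$ of level $k$ with $\psi_Q(\pi(z))\ge\la^k/44>2e^Rh$. Then $B\subset D_Q$, so the $Q$-label is constant along the geodesic, that is, $[z]_Q=[z']_Q$. Proposition~\ref{prop-light}\,(b) gives
\[
d_Z(z,z')\le(c+1)\rho^{k-1}.
\]
This is trivially true also when $k\le0$. Hence $d_Z(z,z')^\al\lesssim\la^k\simeq h$, and so $t\le\tau(z,z')+O(1)$.
\end{proof}

\section{Cutting out a convex subcomplex}\label{sect-core}

\emph{In this section we also fix a function $T:Z\to[0,\infty]$, and let}
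\[
\Gamma=\{y(z,t):z\in Z\text{ and }t\in[0,\infty)\text{ with }t\le T(z)\}.
\]

The space $W$ is in general much larger than $\Gamma$. Our aim is to find a convex subcomplex in which $\Gamma$ is coarsely dense. Finite values of $T$ will be used only for Theorem~\ref{thm-space}\,(b).

Let $K=\{(x,h)\in\HH:|x|^2+h^2\le9n\}$. The interior of this hyperbolic half-space contains $p(o)$, $p(\Gamma)$ and the shadows of all occupied cubes. We say that a connected component of a set $p^{-1}(D_Q)$ is \emph{unused} if it does not meet $\Gamma$. Here $Q$ is any cube, occupied or not.

\begin{deff}
The \emph{filling} $Y$ is obtained from $p^{-1}(K)$ by removing all unused components.
\end{deff}

\begin{lem}\label{lem-convex}
The set $Y$ is closed and convex in $W$, and contains $\Gamma$ and $o$.
\end{lem}

\begin{proof}
The nearest point projection onto $K$ satisfies \eqref{eq-lift}, because $I(u)=\varnothing$ for $u\in\partial K$. As in the proof of Proposition~\ref{prop-W}, it follows that $p^{-1}(K)$ is closed and convex.

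Let $S$ be a component of $p^{-1}(D_Q)$. Since $W$ is locally connected, $S$ is open and $\partial S\subset p^{-1}(C_Q)$. A geodesic which meets $S$ and has its end points outside $S$ would contain a subarc which meets $S$ and has its end points in $\partial S$. This contradicts the convexity of $p^{-1}(C_Q)$. So $W\setminus S$ is convex, and $Y$ is an intersection of closed convex sets. Each of them contains $\Gamma$ and $o$.
\end{proof}

\begin{lem}\label{lem-witness}
Let $y\in Y$, with $p(y)=(x,h)\in D_Q$ for a cube $Q$ of level $j$. Then there is $z\in\pi^{-1}(Q)$ such that $y$ has the $Q$-label $[z]_Q$,
\[
t_j\le T(z)\quad\text{and}\quad d(y,y(z,t_j))\le\log\frac{\la^j}h+O(1).
\]
\end{lem}

\begin{proof}
The component $S$ of $p^{-1}(D_Q)$ containing $y$ also contains a point $y(z,t)\in\Gamma$. Then $\pi(z)\in Q$ and $e^{-t}<\la^j$, so $t_j<t\le T(z)$. The $Q$-label is constant on $S$ and thus equals $[z]_Q$.

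Let $v=(x,2\sqrt n\la^j)$. Then $u\preceq v$ for every $u\in Q\times(0,\la^j]$. If $Q'\in I(v)$, then $D_Q\subset D_{Q'}$ by \eqref{eq-down}, and so also the $Q'$-label is constant on $S$. Hence
\[
y^v=y(z,t)^v=y(z,t_j)^v.
\]
This point is at distance $\log(2\sqrt n\la^j/h)$ from $y$, and within a bounded distance from $y(z,t_j)$.
\end{proof}

\begin{thm}\label{thm-fill}
The filling $Y$ is a $\CAT(-1)$ complex of dimension at most $n+1$, and $\Gamma$ is coarsely dense in $Y$. If $Z$ is doubling, then $Y$ has bounded degree.
\end{thm}

\begin{proof}
By Proposition~\ref{prop-W} and Lemma~\ref{lem-convex}, the space $Y$ is complete and $\CAT(-1)$. The rest of the proof has three steps.

1.\ \emph{Coarse density.}
Let $y\in Y$ and $p(y)=(x,h)$. If $44h\ge\la$, then $(x,h)$ lies in a fixed compact subset of $K$. In this case the point $y^v$, with $v=(x,h+1)$, has no labels and is within a bounded distance from both $y$ and $o$.

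Otherwise, choose $j\ge1$ with $\la^{j+1}\le44h<\la^j$. By \eqref{eq-deep} and Lemma~\ref{lem-psi}, the point $(x,h)$ lies in the shadow of a cube of level $j$. Lemma~\ref{lem-witness} now shows that $\dist(y,\Gamma)=O(1)$.

2.\ \emph{The simplicial structure.}
By Step~1, there is $C$ such that $|x|\le2\sqrt n+Ch$ for all $(x,h)\in p(Y)$. So $p(Y)\cap\partial K$ is contained in a compact subset $E$ of the hyperplane $\Sigma=\partial K$. Take the triangulation from Lemma~\ref{lem-triang} and lift it to every sheet. By part~(a) of that lemma, two lifts of an open simplex are equal or disjoint, and a lifted simplex is determined by its vertices. Thus $W$ is a simplicial complex of dimension $n+1$ with finitely many isometry types of simplices, and $d$ is its length metric.

Each unused component is a union of open simplices. Removing all of them therefore leaves a subcomplex $W'$, and $Y=W'\cap p^{-1}(K)$. If a closed simplex of $W'$ meets $p^{-1}(\Sigma)$, then its projection meets $E$ and so lies on one side of $\Sigma$. It follows that $Y$ is a subcomplex. As $Y$ is convex, its length metric is the restriction of $d$.

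3.\ \emph{Bounded degree.}
Assume that $Z$ is doubling and fix $R>0$. Let $y_0=y(z_0,t)\in\Gamma$ and $p(y_0)=(x,h)$, and let $B$ be the ball in $Y$ with center $y_0$ and radius $R$. We shall show that the fibers of $p|_B$ have bounded cardinality, with a bound depending on $R$ but not on $y_0$. This suffices, because of Step~1 and since the triangulation of $\HH$ has bounded degree and simplices of bounded diameter.

Call an occupied cube $Q$ \emph{critical} if $\partial D_Q$ meets $B_{\HH}(p(y_0),R)$. If $Q$ is occupied but not critical, then the $Q$-label is either undefined or constant on the connected set $B$. It remains to bound the number of critical cubes, and the number of labels that each of them has in $B$.

Let $Q$ be critical and of level $j$. By Lemma~\ref{lem-psi}, we have $\la^j\gtrsim h$ and $\dist(x,\partial Q)\le C_1h$ for some constant $C_1$. In particular, each level has a bounded number of critical cubes. The sides of the cubes of level $j$ lie in hyperplanes on which one coordinate belongs to $\la^j(\frac14+\frac12\Z)$. For the levels $i<j$, that coordinate belongs to $\la^j\Z$, since $1/\la$ is a multiple of $4$. Parallel hyperplanes from the levels $i<j$ are thus at least $\frac14\la^j$ apart. Consequently, at most $n$ levels with $\la^j>8C_1h$ contain critical cubes. Only a bounded number of other levels satisfy $\la^j\gtrsim h$, and so the number of critical cubes is bounded.

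Finally, let $Q$ be critical and of level $j$, and let $y\in B\cap p^{-1}(D_Q)$. By Lemma~\ref{lem-witness}, the $Q$-label of $y$ is $[z]_Q$ for some $z$ with
\[
d(y(z_0,t),y(z,t_j))\le t-t_j+O(1).
\]
Comparing this with \eqref{eq-dist} gives $\tau(z_0,z)\ge t_j-O(1)$, that is, $d_Z(z_0,z)\lesssim\rho^j$. Points from different $\rho^j$-components of $\pi^{-1}(Q)$ are more than $\rho^j$ apart. The doubling condition therefore bounds the number of possible labels.
\end{proof}

\section{$\CAT(-1)$ models of hyperbolic spaces and groups}\label{sect-proofs}

We can now prove the results from the introduction. In each case, the metric on $Z$ is first multiplied by a constant so that $\diam Z\le1$.

\begin{proof}[Proof of Theorem~\ref{thm-bdy}]
Apply Theorem~\ref{thm-fill} with $T\equiv\infty$. Then $Y$ is visual, since the rays $y(z,\cdot\,)$ are coarsely dense. By Proposition~\ref{prop-dist}, the map $z\mapsto\xi_z$ is a biLipschitz embedding of $(Z,d_Z^\al)$ into $\partial Y$.

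Every $\xi\in\partial Y$ is the limit of a sequence $y(z_k,s_k)$. By \eqref{eq-dist}, $\min\{s_k,s_l,\tau(z_k,z_l)\}\to\infty$ as $k,l\to\infty$. Hence $s_k\to\infty$, and $z_k$ converges to some $z$ in the complete space $Z$. Another use of \eqref{eq-dist} shows that $(y(z_k,s_k)|y(z,s_k))\to\infty$, and so $\xi=\xi_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-space}]
(a) Apply Theorem~\ref{thm-fill} to $Z=\partial X$, with $\al=\kappa/\eps$ and $T\equiv\infty$. Then $\tau(z,z')=\kappa(z|z')+O(1)$ for $z\ne z'$.

For $z\in Z$ and $t\ge0$, choose $x(z,t)\in X$ at distance $t$ from the base point $o$ of $X$, on a geodesic from $o$ to a point $w$ with $(w|z)\ge t$. Then $(x(z,t)|z)=t+O(1)$. Lemma~\ref{lem-tree} and \eqref{eq-dist} give
\[
\kappa\,d(x(z,t),x(z',t'))=d(y(z,\kappa t),y(z',\kappa t'))+O(1).
\]
The points $x(z,t)$ are coarsely dense in $X$, by Lemma~\ref{lem-tree} and because $X$ is visual. The points $y(z,\kappa t)$ are coarsely dense in $Y$. The correspondence between them thus defines a rough isometry from $(X,\kappa d)$ to $Y$.

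(b) If $\eps>0$ is small, then \eqref{eq-hyp} and the usual chain construction, see \cite[Section~2.2]{BuSch}, provide a metric $d_Z$ on the set $Z=X$ such that
\[
d_Z(x,x')\simeq e^{-\eps(x|x')}\quad\text{for }x\ne x'.
\]
We show that $Z$ has Nagata dimension at most $n$, following an argument from Mackay--Sisto~\cite[Proposition~3.6]{MS}.

Let $R\ge0$. If $d(o,x)\ge R$, let $x_R$ be the point at distance $R$ from $o$ on a chosen geodesic from $o$ to $x$. By Lemma~\ref{lem-tree} there is $C$, independent of $R$, such that
\[
\bigl|d(x_R,x'_R)-2\max\{R-(x|x'),0\}\bigr|\le C.
\]
Fix an $(n,C+1,D)$-cover of $X$ and pull it back by $x\mapsto x_R$. Add the points with $d(o,x)<R$, as singletons, to the family $\UU_0$. Distinct points from the same set satisfy $(x|x')\ge R-C-D$. Points from different sets of the same family satisfy $(x|x')\le R$. So the diameters of the sets are $\lesssim e^{-\eps R}$, and their separation is $\gtrsim e^{-\eps R}$. This covers all small scales. At the remaining scales, the cover consisting only of $Z$ will do.

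Now apply Theorem~\ref{thm-fill} with $\al=\frac12$ and $T(x)=\kappa d(o,x)$, where $\kappa=\frac12\eps$. Let $\Phi(x)=y(x,T(x))$. Since $(x|x')\le\min\{d(o,x),d(o,x')\}$, formula \eqref{eq-dist} becomes
\[
d(\Phi(x),\Phi(x'))=\kappa d(x,x')+O(1).
\]
If $t\le T(x)$, then $(x|x_{t/\kappa})=t/\kappa$, and so $y(x,t)$ is within a bounded distance from $\Phi(x_{t/\kappa})$. Hence $\Phi(X)$ is coarsely dense in $\Gamma$, and thus in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-group}]
Let $n=\dim\partial G$. Then $n\ge1$, since $G$ is not virtually free. The Cayley graph of $G$ is visual, and $\partial G$ with a visual metric is doubling, see Bonk--Schramm~\cite{BoSc}. By Buyalo--Lebedeva~\cite{BL}, the capacity dimension of the boundary of a hyperbolic group equals its topological dimension. So $\partial G$ has Nagata dimension $n$, and Theorem~\ref{thm-space}\,(a) applies. The complex has dimension exactly $n+1$, by the lower bound from~\cite{BM} recalled in the introduction.
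\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-conf}]
By the definition of the conformal dimension, $\partial G$ carries an Ahlfors $s'$-regular metric $d_Z$, with $s'<s$, which is quasisymmetrically equivalent to a visual metric. It is doubling and has Nagata dimension $\dim\partial G$. Let $Y$ be given by Theorem~\ref{thm-bdy} with $\al=s'/s$. Then $\partial Y$ is Ahlfors $s$-regular and quasisymmetrically equivalent to $\partial G$.

A quasisymmetric homeomorphism between uniformly perfect boundaries of visual geodesic hyperbolic spaces is induced by a quasiisometry between the spaces, see \cite{BoSc} or \cite[Chapter~7]{BuSch}. Hence $Y$ is quasiisometric to $G$, and its dimension is $\dim\partial G+1$ as before.
\end{proof}

\end{document}
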